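\documentclass[12pt,oneside]{amsart}

\usepackage{amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}

\title{Convex hypersurfaces in normed spaces are intrinsically rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a smooth and strongly convex normed space of dimension $n\ge 3$ the inner metric of a closed hypersurface of positive curvature determines both the hypersurface and the norm. In particular, such a space is determined by the inner metric of its unit sphere, while for polyhedral norms this is false.
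\end{abstract}

\maketitle

\section{Introduction}

By a norm on a finite-dimensional real vector space $X$ we mean a convex, positively homogeneous function that is positive away from the origin. It need not be even. A norm is \emph{smooth and strongly convex} if $\frac12\|\cdot\|^2$ is $C^\infty$ on $X\setminus\{0\}$ and has positive definite Hessian there. A hypersurface $M\subset X$ inherits a Finsler metric, and the infimum of lengths of curves in $M$ from one point to another is its \emph{inner metric}. A smooth immersion $\phi$ of $M$ into a normed space $Y$ is \emph{isometric} if $\|d\phi(v)\|_Y=\|v\|_X$ for all $v\in TM$. A smooth hypersurface has \emph{positive curvature} if its second fundamental form is definite everywhere, a property that does not depend on the norm.

In this paper we show (Theorem~\ref{theorem:closed}) that an isometric immersion of a closed hypersurface of positive curvature into a space of the same dimension extends to an isometry of the ambient spaces. The two norms are not assumed to be related in any way. Our motivation is the following question, which goes back to Sch\"affer's study of the inner geometry of spheres \cite{schaffer}; see also the problem survey \cite{ap-problems}.

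\begin{question}
\label{question:schaffer}
Suppose that the unit spheres of two normed spaces of dimension $n\ge 3$ are isometric in their inner metrics. Are the spaces linearly isometric?
\end{question}

In the plane the answer is negative, since the length is the only inner invariant of a closed curve in a symmetric norm. In higher dimensions the usual numerical invariants do not suffice either: the unit spheres of a space and of its dual have the same Holmes--Thompson area and, as \'Alvarez Paiva proved \cite{ap-girth}, the same girth.

Two special cases are known. If one of the spaces is Euclidean then all hyperplanes of the other are Euclidean, and the answer is positive. It is also positive if all tangent spaces of the sphere are isometric to each other, by the solution of Banach's isometric problem \cite{gromov,imn,luyang}. For general smooth norms we know of no earlier answer in any dimension.

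For hypersurfaces in Euclidean space, rigidity is given by the theorems of Cohn-Vossen for $n=3$ and of Beez and Killing for $n\ge4$, see \cite[Chapter~12]{spivak}. Both rest on the Gauss equation, which is not available in a normed space. Indeed, Burago and Ivanov \cite{bi} showed that every Finsler surface is locally isometric to a saddle surface in some $4$-dimensional normed space. In codimension one the conclusion nevertheless survives.

\begin{theorem}
\label{theorem:closed}
Let $X$ and $Y$ be smooth and strongly convex normed spaces of dimension $n\ge 3$, and let $M\subset X$ be the boundary of a convex body, smooth and of positive curvature. Then every isometric immersion $\phi:M\to Y$ has the form $\phi(x)=Lx+c$, where $L:X\to Y$ is a linear isometry.
\end{theorem}

With a single exception, the rigidity is local.

\begin{theorem}
\label{theorem:local}
Let $X$ and $Y$ be as above, let $M\subset X$ be a connected smooth hypersurface of positive curvature, and let $\phi:M\to Y$ be an isometric immersion. Then $\phi$ has positive curvature. Moreover, $\phi$ is the restriction of an invertible affine map, unless $n=3$ and the metric of $M$ is Riemannian.
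\end{theorem}

The exception is necessary, since a small piece of the Euclidean sphere in $\mathbb R^3$ can be bent.

The proof uses the idea by which Karasev and Sharipova \cite[Lemma~3.4]{ks} showed that planar characteristics of a convex body are ellipses. They join a family of plane sections by a connection whose parallel transport is affine. Its holonomy preserves the John ellipse, so nonzero curvature forces the section to be that ellipse. In their setting the connection comes from the symplectic form. Here we first have to construct it, and the main new step (Lemma~\ref{lemma:algebraic}) shows that it exists wherever $\phi$ changes the second fundamental form by more than a factor. The holonomy then makes the metric Riemannian at such points and restores the Gauss equation.

In the last section we deduce the answer to Question~\ref{question:schaffer}.

\begin{corollary}
\label{corollary:spheres}
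Let $X$ and $Y$ be smooth and strongly convex normed spaces of dimension $n\ge3$. Every bijection between their unit spheres that preserves the inner metric is the restriction of a linear isometry $X\to Y$.
\end{corollary}

Some assumption on the norms is needed: Example~\ref{example:polytopes} gives, for every $n\ge 3$, two non-isometric symmetric polyhedral norms with isometric spheres. Our argument does not cover the intermediate case.

\begin{question}
Is Corollary~\ref{corollary:spheres} valid for smooth norms whose unit spheres have points of zero curvature?
\end{question}

\section{Two immersions with the same metric}
\label{section:two}

Until the end of Section~\ref{section:proportional} we work under the hypotheses of Theorem~\ref{theorem:local}. Put $k=n-1$, $X_1=X$, $X_2=Y$, let $f_1$ be the inclusion of $M$, and let $f_2=\phi$. Write $E_j=\frac12\|\cdot\|_{X_j}^2$. The function
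\[
E(v)=E_1(df_1v)=E_2(df_2v)
\]
on $TM$ is half the square of the Finsler metric. For a nonzero $v\in T_mM$, let $p_v\in T_m^*M$ be the differential at $v$ of the restriction of $E$ to $T_mM$. Note that $p_v(v)=2E(v)>0$.

Choose locally a smooth vector field $\nu_j$ transversal to $f_j$. Denoting by $\partial$ the ordinary derivative, decompose
\[
\partial_w(df_jv)=df_j(\nabla^j_wv)+h_j(w,v)\nu_j,\qquad
\partial_w\nu_j=-df_j(W_jw)+\tau_j(w)\nu_j .
\]
Here $\nabla^j$ is a torsion-free connection and $h_j$ is the second fundamental form, which is symmetric. We choose the sign of $\nu_1$ so that $h_1$ is positive definite. The curvature $R^j$ of $\nabla^j$ and the form $h_j$ satisfy the affine structure equations \cite[Chapter~II]{ns}
\begin{gather}
R^j(w,z)v=h_j(z,v)W_jw-h_j(w,v)W_jz,\label{equation:gauss}\\
(\nabla^j_wh_j)(z,v)+\tau_j(w)h_j(z,v)=(\nabla^j_zh_j)(w,v)+\tau_j(z)h_j(w,v).\label{equation:codazzi}
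\end{gather}
Multiplying $\nu_j$ by a function divides $h_j$ by that function and keeps $\nabla^j$. Replacing $\nu_j$ with $\nu_j-df_j(a)$, for a tangent field $a$, keeps $h_j$ and replaces $\nabla^j$ with $\nabla^j+h_j\otimes a$.

For a nonzero tangent vector $v$ put $g_j(v)=dE_j|_{df_jv}(\nu_j)$. If $v$ is a nonvanishing vector field along a curve with velocity $w$, then the chain rule gives
\begin{equation}
\label{equation:derivative}
\frac{d}{dt}E(v)=p_v(\nabla^j_wv)+g_j(v)h_j(v,w),\qquad j=1,2.
\end{equation}
The difference $D(w,v)=\nabla^1_wv-\nabla^2_wv$ is a symmetric tensor, because both connections are torsion-free. Comparing the two formulas \eqref{equation:derivative}, we obtain
\begin{equation}
\label{equation:main}
p_v\bigl(D(v,w)\bigr)=g_2(v)h_2(v,w)-g_1(v)h_1(v,w)\qquad\text{for all } v\neq0 \text{ and all } w.
\end{equation}

\begin{remark}
Identities of this kind, saying that some linear vector fields are tangent to a convex hypersurface along hyperplanes, are the basis of the approach to Banach's problem in \cite{ivanov,imn}. Our identity involves two forms instead of one, but the tensor $D$ is symmetric. The symmetry lets us solve it in every dimension.
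\end{remark}

\begin{lemma}
\label{lemma:algebraic}
For every $m\in M$ there are vectors $a_1,a_2\in T_mM$ such that $D=h_2\otimes a_2-h_1\otimes a_1$ at $m$.
\end{lemma}

\begin{proof}
Choose a basis $e_1,\dots,e_k$ of $T_mM$ with $h_1(e_i,e_l)=\delta_{il}$ and $h_2(e_i,e_l)=s_i\delta_{il}$. We first show that $D(e_i,e_l)=0$ for $i\ne l$.

Fix $e=e_i$ and let $H$ be the span of the other basis vectors, so that $h_1(e,H)=h_2(e,H)=0$. Define $A:H\to T_mM$ by $Aw=D(e,w)$. Apply \eqref{equation:main} to the pairs $(e,w)$ and $(z,e)$. Since $D$ is symmetric, this gives
\begin{equation}
\label{equation:tangent}
p_e(Aw)=0,\qquad p_z(Az)=0\qquad (w\in H,\ z\in H\setminus\{0\}).
\end{equation}
Let $\langle\cdot,\cdot\rangle_e$ be the Hessian of $E|_{T_mM}$ at $e$. It is an inner product, and $\langle e,\cdot\rangle_e=p_e$ by homogeneity. Thus $A$ takes values in the orthogonal complement $K=\ker p_e$ of $e$. Since $e\notin H$, the orthogonal projection $\pi:H\to K$ is an isomorphism.

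For $z,w\in H$ substitute $v=e+tz$ in \eqref{equation:main}, divide by $t$, and let $t\to0$. We get
\[
\langle z,Aw\rangle_e+p_e\bigl(D(z,w)\bigr)=g_2(e)h_2(z,w)-g_1(e)h_1(z,w).
\]
Hence $\langle \pi z,Aw\rangle_e=\langle z,Aw\rangle_e$ is symmetric in $z$ and $w$. In other words, $A\pi^{-1}$ is a self-adjoint operator on $K$.

Suppose that $A\ne0$. Then there is a nonzero $z\in H$ with $Az=\lambda u$, where $u=\pi z$ and $\lambda\neq0$. The vector $u$ lies in the plane spanned by $e$ and $z$. By \eqref{equation:tangent},
\[
p_e(u)=p_z(u)=p_{-z}(u)=0.
\]
So the unit circle of this plane has tangents parallel to $u$ at three different points, namely those on the rays through $e$, $z$, and $-z$. A smooth strictly convex closed curve has only two such points. This contradiction shows that $A=0$.

It follows that $D(v,w)=\sum_i v_iw_id_i$ in the chosen coordinates, where $d_i=D(e_i,e_i)$. Take any $c\in\mathbb R^k$ with $\sum_i c_i=\sum_i s_ic_i=0$ and put $d=\sum_i c_id_i$. If all coordinates of $v$ are nonzero, then the vector $w$ with $w_i=c_i/v_i$ satisfies
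\[
h_1(v,w)=h_2(v,w)=0,\qquad D(v,w)=d.
\]
By \eqref{equation:main} we have $p_v(d)=0$ for such $v$, and by continuity for all $v\ne0$. If $d$ were nonzero, the choice $v=d$ would give a contradiction. Therefore $\sum_i c_id_i=0$ for every $c$ orthogonal to $(1,\dots,1)$ and $(s_1,\dots,s_k)$. This means that $d_i=s_ia_2-a_1$ for some vectors $a_1,a_2$, as required.
\end{proof}

Let $U\subset M$ be the open set where $h_1$ and $h_2$ are linearly independent. It does not depend on the choice of $\nu_1$ and $\nu_2$.

\begin{lemma}
\label{lemma:common}
Near any point of $U$ the fields $\nu_1,\nu_2$ can be chosen so that $\nabla^1=\nabla^2$. If $U$ is empty then the same holds near any point of $M$.
\end{lemma}

\begin{proof}
On $U$ the vectors $a_1,a_2$ of Lemma~\ref{lemma:algebraic} are unique, so they depend smoothly on the point. If $U$ is empty then $h_2$ is a multiple of $h_1$ and we may take $a_2=0$, after which $a_1$ is unique and smooth. In both cases replace $\nu_j$ with $\nu_j-df_j(a_j)$. The new difference tensor is $D+h_1\otimes a_1-h_2\otimes a_2=0$.
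\end{proof}

\section{The second fundamental forms are not proportional}
\label{section:non-proportional}

In this section we assume that $U$ is not empty. On $U$ we use the fields $\nu_j$ of Lemma~\ref{lemma:common}, and we denote the common connection by $\nabla$ and its curvature by $R$. For a nonzero tangent vector $v$ put
\[
\sigma_j(v)=d^2E_j|_{df_jv}(\nu_j,\nu_j)>0 .
\]

\begin{lemma}
\label{lemma:transport}
On $U$ we have $g_1=g_2=0$, the parallel transport of $\nabla$ preserves $E$, and
\begin{equation}
\label{equation:shape}
p_v(W_jw)=\sigma_j(v)h_j(v,w).
\end{equation}
In particular, $\ker W_j=\ker h_j$.
\end{lemma}

\begin{proof}
Since $D=0$, equation \eqref{equation:main} reads $g_1(v)h_1(v,\cdot)=g_2(v)h_2(v,\cdot)$. The covectors $h_1(v,\cdot)$ and $h_2(v,\cdot)$ are independent unless $v$ is an eigenvector of $h_2$ with respect to $h_1$. At a point of $U$ these eigenvectors lie in a finite union of proper subspaces. Hence $g_1$ and $g_2$ vanish on a dense set, and therefore everywhere. Now \eqref{equation:derivative} shows that $E$ is constant on parallel fields.

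Let $v$ be a nonzero parallel field along a curve with velocity $w$. The derivative of $df_jv$ is then $h_j(v,w)\nu_j$. Differentiating the identity $dE_j|_{df_jv}(\nu_j)=0$ along the curve gives
\[
\sigma_j(v)h_j(v,w)-p_v(W_jw)+\tau_j(w)g_j(v)=0,
\]
which is \eqref{equation:shape}. The statement about kernels follows because $\sigma_j>0$ and the covectors $p_v$ span $T_m^*M$.
\end{proof}

Thus the central sections of the unit ball of $X$ parallel to the tangent hyperplanes of $U$ are joined by a connection with linear parallel transport. We can now apply the holonomy argument of \cite{ks}.

\begin{lemma}
\label{lemma:ellipsoids}
The metric of $M$ is Riemannian on $U$.
\end{lemma}

\begin{proof}
Fix $m\in U$ and let $\Gamma$ be the compact group of linear maps of $T_mM$ that preserve $E$. Among the ellipsoids centered at the origin and contained in the unit ball of $T_mM$ there is a unique one of largest volume, the John ellipsoid. By uniqueness $\Gamma$ preserves it, so $\Gamma$ is orthogonal with respect to the corresponding inner product.

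By Lemma~\ref{lemma:transport} the holonomy of every small loop at $m$ lies in $\Gamma$. Hence the operators $R(w,z)$ belong to the Lie algebra of $\Gamma$, and in particular they are skew-symmetric.

The form $h_1$ is nondegenerate, so $W_1$ is invertible. By \eqref{equation:gauss}, for independent $w$ and $z$ the image of $R(w,z)$ is the plane spanned by $W_1w$ and $W_1z$, and every plane in $T_mM$ arises in this way. A skew-symmetric operator of rank two generates all rotations of its image that fix the orthogonal complement. These rotations, taken over all planes, generate $\mathrm{SO}(k)$. Thus $\Gamma\supset \mathrm{SO}(k)$, and the unit ball of $T_mM$ coincides with its John ellipsoid.
\end{proof}

\begin{remark}
The equality $g_1=0$ says that these sections are shadow boundaries of the unit ball. So Lemma~\ref{lemma:ellipsoids} is also a smooth instance of the local Blaschke--Kakutani theorem of \cite{imn-local}. In Finsler terms, Lemma~\ref{lemma:transport} says that the metric is Berwald on $U$, and holonomy was used to study such metrics by Szab\'o \cite{szabo}.
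\end{remark}

Write $2E(v)=\langle v,v\rangle$ on $U$. Then $p_v=\langle v,\cdot\rangle$, and $\nabla$ is the Levi-Civita connection, being torsion-free and metric.

\begin{lemma}
\label{lemma:gauss-codazzi}
We have $n=3$. On $U$ the fields $\nu_j$ can be rescaled so that the following hold.
\begin{enumerate}
\item For every nonzero $v\in T_mM$, the vector $\nu_j$ is a unit normal to $df_j(T_mM)$ with respect to the inner product $d^2E_j|_{df_jv}$.
\item The tensors $\nabla h_1$ and $\nabla h_2$ are totally symmetric.
\item $\det h_1=\det h_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $h_2$ is nondegenerate on $U$. Indeed, a nonzero $w\in\ker h_2=\ker W_2$ would give $R(w,z)=0$ for all $z$ by \eqref{equation:gauss} with $j=2$. This is impossible, since $R(w,z)$ has rank two when $z$ is independent of $w$.

Write $h_j(v,w)=\langle H_jv,w\rangle$. Equation \eqref{equation:shape} says that every nonzero $v$ is an eigenvector of $H_j^{-1}W_j^*$, with eigenvalue $\sigma_j(v)$. Hence $\sigma_j(v)$ depends only on the point of $M$, and we rescale $\nu_j$ to get $\sigma_j=1$. Differentiating $g_j(v)=0$ in a direction $u\in T_mM$, with $m$ fixed, gives $d^2E_j|_{df_jv}(df_ju,\nu_j)=0$. This proves (1).

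Given $w\in T_mM$, choose $v\neq0$ with $h_j(v,w)=0$, which is possible because $k\ge2$. Extend $v$ to a parallel field along a curve with initial velocity $w$. The derivative of $df_jv$ vanishes at the initial point. So differentiating $\sigma_j(v)=1$ there and using (1), we obtain
\[
0=d^2E_j|_{df_jv}(\partial_w\nu_j,\nu_j)=\tau_j(w).
\]
Now (2) follows from \eqref{equation:codazzi}.

Finally, \eqref{equation:shape} has become $\langle v,W_jw\rangle=h_j(v,w)$, and \eqref{equation:gauss} gives
\[
\langle R(w,z)z,w\rangle=h_j(w,w)h_j(z,z)-h_j(w,z)^2,\qquad j=1,2 .
\]
In a basis with $h_1(e_i,e_l)=\delta_{il}$ and $h_2(e_i,e_l)=s_i\delta_{il}$ this means that $s_is_l=1$ for all $i\ne l$. If $k\ge3$ then all the $s_i$ are equal, contrary to the definition of $U$. Hence $k=2$, and $s_1s_2=1$ is (3).
\end{proof}

It remains to understand the boundary of $U$, beyond which the metric could a priori be non-Riemannian. We adapt the index proof of Cohn-Vossen's theorem, using the similarity principle of Bers and Vekua \cite{vekua}.

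\begin{lemma}
\label{lemma:discrete}
The set $M\setminus U$ is discrete, the metric is Riemannian on all of $M$, and $h_2$ is definite everywhere. The surface $M$ is not diffeomorphic to the sphere.
\end{lemma}

\begin{proof}
Let $m_0$ belong to the closure $\overline U$. Take a small disc $\Omega$ around $m_0$ and a nonvanishing smooth vector field $v_0$ on it. The Hessians of $E$ along the fibers, taken at $v_0$, form a smooth Riemannian metric $G$ on $\Omega$, which agrees with $\langle\cdot,\cdot\rangle$ on $U\cap\Omega$. On the whole of $\Omega$, let $\nu_j$ be a smooth unit normal to $f_j$ with respect to $d^2E_j|_{df_jv_0}$. By Lemma~\ref{lemma:gauss-codazzi}(1), on $U\cap\Omega$ these are the previous fields up to sign.

The corresponding forms $h_1,h_2$ are smooth on $\Omega$, and $\det h_1=\det h_2$ on $\overline U\cap\Omega$ by continuity. After shrinking $\Omega$ and choosing the signs of the $\nu_j$, we may therefore assume that both forms are positive definite on $\Omega$. At a point of $\partial U\cap\Omega$ they are proportional and have equal determinants, so they coincide. Consequently the tensor
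\[
Q=\begin{cases} h_2-h_1 &\text{on } U\cap\Omega,\\ 0&\text{on }\Omega\setminus U\end{cases}
\]
is locally Lipschitz. Its zero set is exactly $\Omega\setminus U$.

On $U$ the eigenvalues of $h_2$ with respect to $h_1$ are $s$ and $1/s$, and
\[
\frac{s-1}{s+1}+\frac{1/s-1}{1/s+1}=0.
\]
Hence $Q$ is trace-free with respect to the smooth metric $h_1+h_2$. Shrinking $\Omega$ again, take an isothermal coordinate $\zeta=x+iy$ for this metric. Then $Q_{22}=-Q_{11}$ and $Q=\operatorname{Re}(q\,d\zeta^2)$, where $q=Q_{11}-iQ_{12}$.

By Lemma~\ref{lemma:gauss-codazzi}(2), on $U\cap \Omega$ the expressions $\partial_xQ_{12}-\partial_yQ_{11}$ and $\partial_xQ_{22}-\partial_yQ_{12}$ are linear combinations of the entries of $Q$. The coefficients are formed from the Christoffel symbols of $G$, which we may assume bounded on $\Omega$. Therefore
\[
|\partial_{\bar\zeta}\,q|\le C|q|
\]
on $U\cap\Omega$. The inequality also holds almost everywhere on $\Omega\setminus U$, because the derivative of a Lipschitz function vanishes almost everywhere on its zero set.

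Thus $\partial_{\bar\zeta}q=\mu q$ almost everywhere, with $\mu$ bounded and measurable. The Cauchy transform $\psi$ of $\mu$ is continuous, lies in $W^{1,2}_{\mathrm{loc}}$, and satisfies $\partial_{\bar\zeta}\psi=\mu$. So $qe^{-\psi}$ is holomorphic by Weyl's lemma. It is not identically zero, since $\Omega$ meets $U$. We conclude that the zeros of $q$ are isolated and have positive winding numbers.

In particular, every point of $\overline U$ has a punctured neighborhood contained in $U$. Then $\overline U$ is open, so $\overline U=M$ by connectedness, and $M\setminus U$ is discrete. The metric is Riemannian everywhere by continuity, and we have seen that $h_2$ is definite at every point of $\overline U$.

The positive definite forms $h_1,h_2$ are canonically defined on the dense set $U$, so their local extensions agree. Suppose that $M$ is a sphere, and give it the complex structure determined by an orientation and the metric $h_1+h_2$. Then $q\,d\zeta^2$ is a continuous section of the square of the complex cotangent bundle. The sum of the winding numbers of its zeros is nonnegative, whereas the Chern number of this bundle is $-2\chi(M)=-4$. This is a contradiction.
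\end{proof}

\section{The second fundamental forms are proportional}
\label{section:proportional}

The remaining case is the classical uniqueness argument of affine differential geometry, which we include for completeness.

\begin{lemma}
\label{lemma:affine}
If $U$ is empty then $f_2=Lf_1+c$, where $L:X_1\to X_2$ is an invertible linear map that preserves the norm of every vector tangent to $M$.
\end{lemma}

\begin{proof}
Choose the fields $\nu_j$ locally as in Lemma~\ref{lemma:common} and write $h_2=sh_1$. At each point define a linear map $L:X_1\to X_2$ by $L\circ df_1=df_2$ and $L\nu_1=s\nu_2$. Since $\nabla^1=\nabla^2$, in local coordinates we have
\[
\partial_af_2=L\,\partial_af_1,\qquad \partial_a\partial_bf_2=L\,\partial_a\partial_bf_1 .
\]
The first and second derivatives of $f_1$ span $X_1$. So these identities determine $L$ uniquely, and $L$ is a smooth function on all of $M$.

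Comparing the two identities gives $(\partial_bL)\partial_af_1=0$. Differentiate this in the $i$-th coordinate and put $N_b=(\partial_bL)\nu_1$ to get
\[
(\partial_i\partial_bL)\partial_af_1+(h_1)_{ia}N_b=0 .
\]
Hence $(h_1)_{ia}N_b=(h_1)_{ba}N_i$. Use coordinates in which $h_1$ is the identity matrix at the given point, and take $i=a\ne b$. This yields $N_b=0$, so $\partial_bL=0$. As $M$ is connected, both $L$ and $f_2-Lf_1$ are constant.

We have $E_2\circ L=E_1$ on the set of vectors tangent to $M$. This set has nonempty interior in $X_1$, because the map $TM\to X_1$, $v\mapsto df_1v$, is a submersion at every $v\neq0$ by the nondegeneracy of $h_1$. At a nonzero interior point the Hessian of $E_2\circ L$ equals that of $E_1$, which is positive definite. Therefore $L$ is injective, and hence invertible.
\end{proof}

We can now finish the proofs of both theorems. If $U$ is empty then $\phi$ is the restriction of an invertible affine map by Lemma~\ref{lemma:affine}, and so it has positive curvature. If $U$ is not empty then Lemmas~\ref{lemma:gauss-codazzi} and~\ref{lemma:discrete} show that $n=3$, the metric is Riemannian, and $\phi$ again has positive curvature. This proves Theorem~\ref{theorem:local}.

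In Theorem~\ref{theorem:closed} the hypersurface $M$ is diffeomorphic to a sphere, so the same two lemmas force $U$ to be empty. Every vector of $X$ is tangent to $M$ at some point. Hence the map $L$ of Lemma~\ref{lemma:affine} is a linear isometry.

\section{Unit spheres with the same inner metric}
\label{section:spheres}

We use the Finsler version of the Myers--Steenrod theorem \cite{denghou,mt}: \emph{A distance-preserving bijection between connected smooth Finsler manifolds, reversible or not, is a smooth diffeomorphism whose differential preserves the norms of tangent vectors.}

\begin{proof}[Proof of Corollary~\ref{corollary:spheres}]
Let $S_X$ and $S_Y$ be the unit spheres. By the quoted theorem, the given bijection $\phi:S_X\to S_Y$ is an isometric immersion of $S_X$ into $Y$. The sphere $S_X$ has positive curvature because the norm is strongly convex. By Theorem~\ref{theorem:closed} we have $\phi(x)=Lx+c$ with $L$ a linear isometry. Then $S_Y=\phi(S_X)=S_Y+c$, and the compactness of $S_Y$ gives $c=0$.
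\end{proof}

The inner metric only sees the central sections parallel to tangent hyperplanes. A polytope has finitely many of these, which leaves room for a counterexample.

\begin{example}
\label{example:polytopes}
Let $k=n-1\ge2$ and $C=[-1,1]^k$. Consider the functions
\[
u_1(y)=\min\left\{\frac12,\ 1-\|y\|_\infty\right\},\qquad
u_2(y)=\min\left\{u_1(y),\ \frac{k-\|y\|_1}{n}\right\}
\]
on $C$. Both are even, concave, nonnegative, zero on $\partial C$, and $1$-Lipschitz with respect to $\|\cdot\|_\infty$. Let $Z_j$ be the space $\mathbb R^k\times\mathbb R$ normed by the symmetric polytope
\[
B_j=\{(y,t)\mid y\in C,\ |t|\le 1+u_j(y)\}.
\]
The boundary of $B_j$ consists of the wall $\partial C\times[-1,1]$ and the two graphs $t=\pm(1+u_j(y))$.

The two functions agree on the coordinate hyperplanes. Indeed, if some $y_i$ is zero and $r=\|y\|_\infty$, then
\[
\frac{k-\|y\|_1}{n}\ge\frac{k-(k-1)r}{n}\ge\min\left\{\frac12,\ 1-r\right\}.
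\]
The last inequality holds because the middle term equals $\frac12$ at $r=\frac12$ and has slope between $-1$ and $0$.

Let $\Theta:\partial B_1\to\partial B_2$ be the identity on the wall, and let it move the points of the graphs vertically. This is a piecewise affine homeomorphism, and we check that it preserves the norms of tangent vectors on each piece. A vector $(\eta,\theta)$ tangent to one of the graphs satisfies $|\theta|\le\|\eta\|_\infty$, so its norm in either space is $\|\eta\|_\infty$. This quantity is not changed by $\Theta$. A vector tangent to a facet of the wall lies in a hyperplane $\{y_i=0\}$, and on this hyperplane the norms of $Z_1$ and $Z_2$ coincide. Thus $\Theta$ preserves lengths of curves and is an isometry of the inner metrics.

On the other hand, each graph of $B_1$ has $2k+1$ facets. Each graph of $B_2$ has facets in all the same hyperplanes, as one sees near $y=0$ and near the centers of the facets of $C$. It also has $2^k$ further facets, since $u_2=k/(2n)<u_1$ at the points $(\pm\frac12,\dots,\pm\frac12)$. The polytopes have different numbers of facets, so $Z_1$ and $Z_2$ are not linearly isometric.
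\end{example}

\end{document}
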